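\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fM}{\mathfrak M}
\newcommand{\E}{\mathsf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Zaremba's problem above dimension $1/\sqrt2$\\ and a sharp restriction theorem for continued fractions}
\author{Claude}
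\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Which integers are denominators of continued fractions with digits in a given finite set? The answer is expected to depend on the Hausdorff dimension $\delta$ of the associated Cantor set, with threshold $1/2$. We prove that for $\delta>1/\sqrt2=0.7071\ldots$ almost every admissible integer is a denominator, with an asymptotic formula for its number of numerators. The lowest published threshold was $0.7748\ldots$. For $1/2\le\delta\le1/\sqrt2$ we find $X^{\delta(1+2\delta)/(1+\delta)-\eps}$ denominators up to $X$. The exponent exceeds $0.9976$ for the digits $1,2,3$ and $0.7156$ for the digits $1,2$. Every large integer is a sum of three denominators with digits $1$ and $2$. These results come from a discrete restriction theorem: for $\delta\ge1/2$, the exponential sum over the pairs (numerator, denominator) has square-root cancellation in $L^s(\T^2)$ up to the critical exponent $s=2/\delta$. Its proof combines the two-ends Furstenberg estimate of Wang and Wu with the mixing of $\SL_2(\Z)$ on the torus. No expansion in congruence quotients is used.
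\end{abstract}

\section{Introduction}

Given a few allowed digits, for which $n$ does some reduced fraction $a/n$ have a continued fraction that uses only those digits? The digits $1$ and $2$ give $5/13=[0;2,1,1,2]$, while both reduced fractions with denominator $6$ need a digit of size at least $4$. Zaremba \cite{Zaremba} conjectured that digits up to $5$ suffice for every $n$, and Niederreiter \cite{Nied} that digits up to $3$ suffice for all large $n$.

Small digits make the multiples of $a$ spread evenly modulo $n$. Chaudhary and Khandelwal \cite{CK} measure the spread by a functional $\Phi(n,a)$ and ask for the typical size of its minimum $m(n)$ over $a$. Their upper bound is limited by the digit rules that are known to reach almost all denominators. That limitation is the subject of this paper.

Let $\cG$ be a finite set of at least two words in the positive integers, all of the same even length. An alphabet $\mathcal A$ corresponds to $\cG=\mathcal A^2$. Let $\Gamma$ be the set of finite concatenations of words of $\cG$, and $\delta\in(0,1)$ the Hausdorff dimension of the set of continued fractions given by infinite concatenations. Write $b(\gamma)/d(\gamma)$ for the reduced value of the word $\gamma$, and put
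\[
\cR(n)=\#\{\gamma\in\Gamma:\ d(\gamma)=n\}.
\]
Then $\sum_{n\le X}\cR(n)\sim c_\Gamma X^{2\delta}$ with $c_\Gamma>0$. An integer is \emph{admissible} if it is congruent to some $d(\gamma)$ modulo every $q$. Following Hensley \cite{Hensley} and Bourgain and Kontorovich \cite{BK}, one expects almost all admissible integers to occur once $\delta>1/2$.

The singular series $\fS(n)$, defined in Section~\ref{sec:den}, is positive exactly at the admissible integers. For an alphabet containing $1$ and $2$ it equals $\zeta(2)\varphi(n)/n$.

\begin{maintheorem}\label{A}
If $\delta>1/\sqrt2$, then
\[
\sum_{n\le X}\bigl|\cR(n)-2\delta c_\Gamma\,\fS(n)\,n^{2\delta-1}\bigr|^2=o(X^{4\delta-1}).
\]
Hence $\cR(n)\sim2\delta c_\Gamma\fS(n)n^{2\delta-1}$ for the admissible $n$ outside a set of density zero.
\end{maintheorem}

The alphabet $\{1,2,3\}$ has dimension $0.705660\ldots$ and $\{1,2\}$ has dimension $0.531280\ldots$ \cite{Hensley,PV}. Theorem~\ref{A} thus misses the first by less than $0.0015$, and we do not prove Niederreiter's conjecture for almost all $n$. Below the threshold the results are expressed through
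\[
\beta=\frac{\delta(1+2\delta)}{1+\delta},
\]
which equals $1$ at $\delta=1/\sqrt2$.

\begin{maintheorem}\label{B}
If $1/2\le\delta\le1/\sqrt2$, then $\#\{n\le X:\cR(n)>0\}\gg X^{\beta-\eps}$ for every $\eps>0$. In particular there are $\gg X^{0.9976}$ denominators up to $X$ with digits in $\{1,2,3\}$, and $\gg X^{0.7156}$ with digits in $\{1,2\}$. Every sufficiently large integer is a sum of three denominators with digits in $\{1,2\}$.
\end{maintheorem}

Both theorems rest on the next one, which reaches the dimension $1/2$. Write $e(x)=e^{2\pi ix}$.

\begin{maintheorem}\label{C}
If $\delta\ge1/2$, then for all $s\ge2$ and $\eps>0$,
\[
\int_{\T^2}\Bigl|\sum_{\gamma\in\Gamma,\ d(\gamma)\le X}e\bigl(b(\gamma)x+d(\gamma)y\bigr)\Bigr|^s\,dx\,dy\ll X^\eps\bigl(X^{\delta s}+X^{2\delta s-2}\bigr).
\]
\end{maintheorem}

This is sharp up to $X^\eps$. The first term is forced by Parseval's identity and the second by a neighborhood of the origin. They meet at $s=2/\delta$.

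\paragraph{Good lattice points} The Zaremba index $\rho(a,n)$ is the minimum of $\max(1,|h_1|)\max(1,|h_2|)$ over the nonzero integer solutions of $h_1+h_2a\equiv0\pmod n$. Digits up to $4$ guarantee $\rho/n$ of about $1/\sqrt{32}=0.176\ldots$, and digits up to $3$ would guarantee about $1/\sqrt{21}=0.218\ldots$. We recover nearly all of the difference, since $13/60=0.216\ldots$.

\begin{maincorollary}\label{D}
For all $n$ outside a set of density zero:
\begin{enumerate}
\item[(i)] some reduced fraction $a/n$ has digits at most $4$, every $4$ standing between two $3$'s, and $\rho(a,n)\ge13n/60$;
\item[(ii)] $m(n)<0.58\,n^2\log n$.
\end{enumerate}
\end{maincorollary}

Part (ii) lowers the constant $0.584$ of \cite[Thm.~C]{CK} and uses a computer-assisted count from that paper.

\paragraph{Method} Splitting a prefix off each word writes the sum in Theorem~\ref{C} as an average of shorter sums, composed with automorphisms of $\T^2$. One function majorizes all the shorter sums. The automorphisms pull its level sets back to families of thin tubes, whose directions form a set of dimension $\delta$. Where the long sum is large, many tubes meet. A Furstenberg estimate and an orthogonality argument show that this takes many tubes. Mixing on $\T^2$ shows that they come from many different cells. The bounds combine without loss at $s=2/\delta$, which closes an induction on scales.

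To pass to denominators, we restrict the sum to a circle in $\T^2$ and move that circle by the prefixes. The images are closed lines, which meet rarely. The threshold $1/\sqrt2$ is the dimension at which they fill the torus just in time.

\paragraph{Related work} Bourgain and Kontorovich \cite{BK} proved that almost all admissible integers occur when $\delta>307/312$. The threshold was lowered to $5/6$ by Frolenkov and Kan \cite{FK} for a positive proportion and by Huang \cite{Huang} for density one, and in several steps by Kan, most recently to $(\sqrt{40}-4)/3=0.7748\ldots$ \cite{Kan}. The density-one theorems give $\cR(n)\gg n^{2\delta-1.001}$ rather than an asymptotic formula. Unlike Theorem~\ref{A}, they bound the exceptional set at an explicit rate; see also \cite{MOW}. For $\delta>1/2$ the counting exponent in \cite{BK} is $\delta+(2\delta-1)(1-\delta)/(5-\delta)$, with later improvements in \cite{FK}. The preprints of Shkredov \cite{Shk} and Zhang \cite{Zhang} claim Zaremba's conjecture for every denominator with a very large bound on the digits. They do not cover small alphabets, and we do not use them.

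Several ideas are borrowed. Wang and Wu \cite{WW1} introduced two-ends Furstenberg estimates into restriction theory. The estimate we quote \cite{WW2} builds on the solution of the Furstenberg set problem by Orponen and Shmerkin \cite{OS} and Ren and Wang \cite{RW}. The removal of narrow points follows Bourgain and Guth \cite{BG}. Bourgain, Furman, Lindenstrauss, and Mozes \cite{BFLM} applied projection theorems to sets of large Fourier coefficients of random walks on the torus. Lemma~\ref{mix} is a form of Haagerup's inequality \cite{Haag}, and Lemma~\ref{equi} is a renewal theorem in the manner of Lalley \cite{Lalley}.

\paragraph{Organization} Sections~\ref{sec:not} and~\ref{sec:tools} set up notation and three tools. Theorem~\ref{C} is proved in Section~\ref{sec:restr} and transferred to the circle in Section~\ref{sec:circle}. Section~\ref{sec:den} deduces Theorems~\ref{A} and~\ref{B}, and Section~\ref{sec:lat} deduces Corollary~\ref{D}. Section~\ref{sec:open} lists open problems, and the appendix proves Lemma~\ref{equi}.

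\section{Notation}\label{sec:not}

\paragraph{Words and matrices} We identify a word $a_1\dots a_k\in\Gamma$ with
\[
\gamma=\sm011{a_1}\cdots\sm011{a_k}=\sm{b'}{b}{d'}{d}\in\SL_2(\Z),
\]
and the empty word with the identity. All entries lie in $[0,d]$. Let $w_\gamma=(b,d)^{\mathsf T}$ be the second column and $v_\gamma=(d',d)$ the second row. Then $d(\gamma\gamma')=v_\gamma w_{\gamma'}$, so
\begin{equation}\label{mult}
d(\gamma)d(\gamma')\le d(\gamma\gamma')\le2d(\gamma)d(\gamma').
\end{equation}
The slopes $\sigma_\gamma=b/d=[0;a_1,\dots,a_k]$ and $\sigma^*_\gamma=d'/d=[0;a_k,\dots,a_1]$ each determine $\gamma$, because $k$ is even.

Points of $\T^2$ are rows, $\gamma$ acts by $\xi\mapsto\xi\gamma$, and $\|\cdot\|$ is the distance to $0$ on a torus. We write $|A|$ for Haar measure. Implied constants may depend on $\cG$ and on fixed parameters.

Let $G_q$ be the image of $\Gamma$ in $\SL_2(\Z/q\Z)$. It is a group.

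\begin{lemma}\label{equi}
There is $c_\Gamma>0$ such that, for each fixed $q\ge1$ and $g\in G_q$,
\[
\#\{\gamma\in\Gamma:\ d(\gamma)\le X,\ \gamma\equiv g\ (\mathrm{mod}\ q)\}\sim c_\Gamma X^{2\delta}/\#G_q .
\]
\end{lemma}

\paragraph{Prefixes} For $Y\ge1$ let $\Omega(Y)$ consist of the $\gamma\in\Gamma$ with $d(\gamma)\ge Y$ that have no proper prefix in $\Gamma$ with this property. Every $\gamma$ with $d(\gamma)\ge Y$ has exactly one prefix in $\Omega(Y)$. On $\Omega(Y)$ we have $d\asymp Y$. Hence $\#\Omega(Y)\ll Y^{2\delta}$, and distinct slopes are $\gg Y^{-2}$ apart.

For an interval $I$ with $Y^{-2}\le|I|\le1$,
\begin{equation}\label{frost}
\#\{\gamma\in\Gamma:\ d(\gamma)\asymp Y,\ \sigma_\gamma\in I\}\ll(|I|Y^2)^\delta .
\end{equation}
To see this, we may assume that $|I|Y^2$ is large. The prefix of $\gamma$ in $\Omega(|I|^{-1/2})$ has slope within $|I|$ of $I$, so it has $O(1)$ possible values. The rest of the word has $d\ll Y|I|^{1/2}$ by \eqref{mult}, and Lemma~\ref{equi} counts it. Reversing the words gives \eqref{frost} for $\sigma^*_\gamma$.

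\paragraph{The smoothed sum} From now on $\delta\ge1/2$ and $p=2/\delta\in(2,4]$. Fix a smooth $\psi\ge0$, positive exactly on $(1/2,2)$, with $\sum_{j\in\Z}\psi(x/2^j)=1$ for $x>0$. The scales $M,N,U,Y,Z$ in Sections~\ref{sec:tools} to~\ref{sec:den} are powers of two. Put
\[
g_M(\xi)=M^{-2\delta}\sum_{\gamma\in\Gamma}\psi\Bigl(\frac{d(\gamma)}M\Bigr)e(\xi w_\gamma),\qquad
\E(M)=\max_{1\le U\le M}U^2\|g_U\|_p^p .
\]
Then $g_M\ll1$ and $\|g_M\|_2^2\ll M^{-2\delta}$.

We use the standard sampling inequality. If $F$ is a trigonometric polynomial of degree $O(M)$, and $\cX$ has at most one point in each square of the grid of side $1/M$, then
\begin{equation}\label{sample}
\sum_{\xi\in\cX}|F(\xi)|^s\ll M^2\|F\|_s^s\qquad(s\ge1).
\end{equation}

\section{A majorant, mixing, and incidences}\label{sec:tools}

Let $M=YU$ with $U\ge2$. Splitting off prefixes gives
\begin{equation}\label{split}
g_M(\xi)=Y^{-2\delta}\sum_{\gamma\in\Omega(Y)}h_\gamma(\xi\gamma),\qquad
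h_\gamma(\eta)=U^{-2\delta}\sum_{\gamma'\in\Gamma}\psi\Bigl(\frac{v_\gamma w_{\gamma'}}M\Bigr)e(\eta w_{\gamma'}).
\end{equation}
By \eqref{mult}, only words with $U\ll d(\gamma')<2U$ occur in $h_\gamma$. For $z$ in the grid $(U^{-1}\Z/\Z)^2$ put
\[
H(z)=\sup_{\gamma\in\Omega(Y)}\ \sup_{\eta\in\T^2}|h_\gamma(\eta)|\,(1+U\|\eta-z\|)^{-3}.
\]
If $z(\eta)$ denotes a grid point nearest to $\eta$, then $|h_\gamma(\eta)|\ll H(z(\eta))\ll1$ for every $\gamma$.

\begin{lemma}[Majorant]\label{maj}
$\sum_zH(z)^p\ll\E(2U)$. In particular $\|h_\gamma\|_p^p\ll U^{-2}\E(2U)$.
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth bump function equal to $1$ on $[0,2]^2$. Let $K_\gamma$ have Fourier coefficients $\psi(v_\gamma w/M)\chi(w/U)$. They are a smooth function of $w/U$ with bounds independent of $\gamma$, so $|K_\gamma(\eta)|\ll U^2(1+U\|\eta\|)^{-3}$. Moreover $h_\gamma=\sum_{U'}(U'/U)^{2\delta}g_{U'}*K_\gamma$, where $U'$ runs over $O(1)$ powers of two with $U\ll U'\le2U$. Therefore
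\[
H(z)\ll\sum_{U'}\int_{\T^2}|g_{U'}(\zeta)|\,U^2(1+U\|\zeta-z\|)^{-3}\,d\zeta .
\]
Apply H\"older's inequality and sum over $z$.
\end{proof}

\begin{lemma}[Mixing]\label{mix}
For measurable $A,A'\subset\T^2$,
\[
\sum_{\gamma\in\Omega(Y)}|A\gamma\cap A'|\ll Y^{2\delta}|A||A'|+Y^\delta\log(2Y)\,(|A||A'|)^{1/2}.
\]
\end{lemma}

\begin{proof}
By Parseval's identity, $|A\gamma\cap A'|=\sum_w\widehat{1_{A'}}(w)\overline{\widehat{1_A}(\gamma w)}$. The frequency $w=0$ gives the first term. For the others we use Schur's test with the weight $|w|^{-\delta}$. It suffices to show that
\[
\sum_{\gamma\in\Omega(Y)}|\gamma^{\pm1}w|^{-\delta}\ll Y^\delta\log(2Y)\,|w|^{-\delta}\qquad(w\ne0).
\]
Always $|\gamma^{\pm1}w|\gg|w|/Y$. One coordinate of $\gamma w$ is $d\,(\sigma^*_\gamma w_1+w_2)$, and one coordinate of $\gamma^{-1}w$ is $d\,(w_1-\sigma_\gamma w_2)$. So for $Y^{-2}\le t\le1$, the condition $|\gamma^{\pm1}w|\le tY|w|$ confines a slope of $\gamma$ to an interval of length $O(t)$. By \eqref{frost} it holds for $O((tY^2)^\delta)$ words. Each of the $O(\log2Y)$ dyadic ranges of $|\gamma^{\pm1}w|$ thus contributes $O(Y^\delta|w|^{-\delta})$.
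\end{proof}

The third tool is \cite[Thm.~1.5]{WW2}. We state it for the lines $y=\xi_1x+\xi_2$, shaded by discs of radius $1/R$ around $k$ of their points.

\begin{theorem}[Wang and Wu]\label{WW}
Fix $0<\alpha<2$, $0<\eps_2<\eps_1<1$, $C\ge1$, and $\eps>0$, and put $\alpha^*=\min(\alpha,2-\alpha)$. Let $P\subset[0,1]^2$ be $R^{-1}$-separated, with at most $C(rR)^\alpha$ points in every disc of radius $r\in[R^{-1},1]$. For each $\xi\in P$ let $\Theta(\xi)\subset[0,1]$ be a $(CR)^{-1}$-separated set of $k$ numbers. Suppose that $\Theta(\xi)$ has at most $CR^{-\eps_2}k$ elements in every interval of length $R^{-\eps_1}$, and at most $G(rR)^{\alpha^*}$ elements in every interval of length $r\in[R^{-1},1]$. Then the points $(\sigma,\sigma\xi_1+\xi_2)$, with $\xi\in P$ and $\sigma\in\Theta(\xi)$, meet
\[
\gg R^{-\eps-\alpha\eps_1/2}\,G^{-1/2}R^{-\alpha/2}\,k^{3/2}\,\#P
\]
squares of the grid of side $1/R$.
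\end{theorem}

\section{The restriction theorem}\label{sec:restr}

\begin{theorem}\label{main}
$\E(M)\ll M^\eps$ for every $\eps>0$.
\end{theorem}

This implies Theorem~\ref{C}. Indeed $\|M^{2\delta}g_M\|_p\ll M^{\delta+\eps}$. Sum over $M\le2X$ and impose the cutoff $d\le X$, which is bounded on $L^p$ by the theorem of M.~Riesz. This gives the case $s=p$. The other cases follow by interpolation with $s=2$ and $s=\infty$.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\omega=\limsup\log\E(M)/\log M$, which is at most $2$, and suppose that $\omega>0$. We work along a sequence of $M$ with $M^2\|g_M\|_p^p=M^{\omega+o(1)}$, and write $A\lessapprox B$ for $A\le M^{o(1)}B$. Thus $\E(U)\lessapprox U^\omega$ for $U\le2M$.

\medskip\noindent\emph{Step 1: a sparse level set.}
Classify the squares of side $1/M$ by the dyadic size of the supremum of $|g_M|$ on them. Those with supremum below $1/M$ contribute at most $1$ to $M^2\|g_M\|_p^p$. So there are $\lambda\ge1/(2M)$ and a set $\cX$, with at most one point in each square, such that
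\begin{equation}\label{level}
|g_M|\ge\lambda\ \text{ on }\cX,\qquad \lambda^p\,\#\cX\gtrapprox M^\omega .
\end{equation}
By \eqref{sample}, $\lambda^2\#\cX\ll M^{2-2\delta}$. Hence $M^\omega\lessapprox(M^2/\#\cX)^{(1-\delta)/\delta}$. Since $\delta\ge1/2$,
\begin{equation}\label{sparse}
\#\cX\lessapprox M^{2-\omega}.
\end{equation}

\medskip\noindent\emph{Step 2: choice of scale.}
We apply the usual uniformization, pigeonholing from fine to coarse along scales of ratio about $\log M$. It loses a factor $M^{o(1)}$ in $\#\cX$. Afterwards, for each power of two $r\le M$, every dyadic square of side $r/M$ that meets $\cX$ contains $n(r)M^{o(1)}$ of its points. Along a subsequence, $\log n(r)/\log M=a(\log r/\log M)+o(1)$ uniformly in $r$, where $a$ is nondecreasing and $2$-Lipschitz with $a(0)=0$.

Fix a small $\eps>0$. Choose $\alpha\in(0,2)$ within $\eps$ of $\limsup_{t\to0}a(t)/t$. There is $t\in(0,\omega/10]$ with
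\[
a(t)\ge(\alpha-2\eps)t,\qquad a(t')\le(\alpha+2\eps)t'\quad(0\le t'\le t).
\]
Choose $Y$ with $R:=Y^2=M^{t+o(1)}$, and put $U=M/Y$. Write $A\lesssim B$ if $A\le R^{C\eps}B$ for large $M$, with $C$ absolute. This absorbs the factors $M^{o(1)}$.

Call the dyadic squares of side $R/M$ \emph{boxes}. A box that meets $\cX$ contains $R^{\alpha+O(\eps)}$ of its points. For $1\le r\le R$, a square of side $r/M$ contains $\lesssim r^\alpha$ of them.

\medskip\noindent\emph{Step 3: removing narrow points.}
Take $Y_1\asymp R^\eps$. For $\gamma_1\in\Omega(Y_1)$ let $g^{\gamma_1}$ be the part of $g_M$ formed by the words with prefix $\gamma_1$. Apply \eqref{split} and Lemma~\ref{maj} with $Y_1$ in place of $Y$. Since $2\delta p=4$, \eqref{sample} gives
\[
\sum_{\gamma_1}\sum_{\xi\in\cX}|g^{\gamma_1}(\xi)|^p\ll Y_1^{2\delta}\,M^2\,Y_1^{-4}\,(M/Y_1)^{-2}\,\E(M)\lessapprox Y_1^{2\delta-2}\lambda^p\,\#\cX .
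\]
Put $c=(1-\delta)/p$. It follows that at least half of the points $\xi\in\cX$ satisfy $|g^{\gamma_1}(\xi)|\le\lambda Y_1^{-c}$ for all $\gamma_1$. The terms $g^{\gamma_1}(\xi)$ smaller than $\lambda Y_1^{-2}$ add up to $o(\lambda)$. So each of these points has at least $Y_1^c/2$ prefixes $\gamma_1$ with $|g^{\gamma_1}(\xi)|\ge\lambda Y_1^{-2}$.

\medskip\noindent\emph{Step 4: wave packets.}
Now use \eqref{split} with $Y$ and $U$. Let $\phi$ be a Schwartz function with $\widehat\phi(0)=1$ and with $\widehat\phi$ supported in a small disc around $0$. Let $\phi_z$ be the periodization of $\phi(U(\eta-z))$. By Poisson summation, $\sum_z\phi_z=1$ on $\T^2$. For every fixed $A$,
\[
|h_\gamma(\eta)\phi_z(\eta)|\ll H(z)(1+U\|\eta-z\|)^{-A}.
\]
The $z$ with $H(z)\le M^{-2}$ contribute $O(M^{-2})$ to $g^{\gamma_1}$, which is negligible. Divide the other $z$ into $O(\log M)$ classes by the dyadic size of $H(z)$. Pigeonholing gives one class $\cZ$, on which $H(z)\asymp H_0$, and a set $\cX_1\subset\cX$ with $\#\cX_1\gtrapprox\#\cX$, with the following property. Put
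\[
f_\gamma(\xi)=R^{-\delta}\sum_{z\in\cZ}(h_\gamma\phi_z)(\xi\gamma),\qquad\kappa=\lambda/H_0 .
\]
Then each $\xi\in\cX_1$ has $k_2\gtrapprox Y_1^c$ prefixes $\gamma_1\in\Omega(Y_1)$ with
\begin{equation}\label{broad}
\Bigl|\sum_{\gamma\in\Omega(Y),\ \gamma\text{ extends }\gamma_1}f_\gamma(\xi)\Bigr|\gtrsim\lambda .
\end{equation}

Call $\gamma$ \emph{active} at $\xi$ if $\xi\gamma$ is within $R^\eps/U$ of $\cZ$. Always $f_\gamma(\xi)\ll R^{-\delta}H_0$, and $f_\gamma(\xi)\ll M^{-10}$ if $\gamma$ is not active. So there is an integer $k_1\ge1$, with $k_1\gtrsim\kappa R^\delta$, such that each prefix in \eqref{broad} has at least $k_1$ active extensions. Choose exactly $k_1$ for each of the $k_2$ prefixes, and let $\Theta(\xi)$ be the set of their slopes $\sigma_\gamma$. Its size is
\[
k=k_1k_2\gtrsim\kappa R^\delta .
\]
As $k\ll R^\delta$, we have $\kappa\lesssim1$. An interval of length $R^{-2\eps}$ contains slopes from only $O(1)$ prefixes $\gamma_1$. It therefore contains at most $R^{-c\eps/2}k$ elements of $\Theta(\xi)$.

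\medskip\noindent\emph{Step 5: each box meets many tubes.}
Let $\mathcal B$ be the set of boxes that contain $\gtrsim R^\alpha$ points of $\cX_1$, with the implied power chosen so that these boxes hold at least half of $\cX_1$. Then $\#\mathcal B=R^{-\alpha+O(\eps)}\#\cX$. For $B\in\mathcal B$ let $T(B)$ be the number of pairs $(\gamma,z)\in\Omega(Y)\times\cZ$ for which $z\gamma^{-1}$ is within $R^{1+2\eps}/M$ of $B$. Since $Y/U=R/M$, the pair $(\gamma,z)$ is counted whenever $z$ makes $\gamma$ active at a point of $B$. Put $T=\min_BT(B)\ge1$. We claim that
\begin{align}
T&\gtrsim\kappa^2R^{\alpha+2\delta-1},\label{orth}\\
T&\gtrsim\kappa^{3/2}R^{(3\delta+\alpha)/2}\,R^{-\max(0,\,\delta-\alpha^*)/2}.\label{inc}
\end{align}

For \eqref{orth}, consider a frequency $w=(w_1,w_2)^{\mathsf T}$ of $h_\gamma\phi_z$. If the support of $\widehat\phi$ is small enough, then $w_2\asymp U$ and $-w_2/2\le w_1\ll U$. The corresponding frequency $(y_1,y_2)^{\mathsf T}=\gamma w$ of $f_\gamma$ satisfies
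\[
y_2\asymp M,\qquad y_1-\sigma_\gamma y_2=w_1/d(\gamma)\ll M/R .
\]
Let $\chi_B$ be a trigonometric polynomial of degree at most $M/R$, with $|\chi_B|\gg1$ on $B$, that is bounded and decays rapidly away from $B$ at scale $R/M$. The slopes $\sigma_\gamma$ are $\gg1/R$ apart, so the spectra of the functions $\chi_Bf_\gamma$ have bounded overlap. Square \eqref{broad}, sum over $\gamma_1$ and $\xi\in\cX_1\cap B$, and use \eqref{sample}:
\[
\lambda^2R^\alpha\lesssim M^2\sum_\gamma\|\chi_Bf_\gamma\|_2^2\ll M^2R^{-2\delta}H_0^2\,U^{-2}\,T(B)+M^{-10}.
\]
Here the pairs $(\gamma,z)$ not counted by $T(B)$ are absorbed in $M^{-10}$, by the decay of $\chi_B$ and $\phi_z$. Since $M^2/U^2=R$, this is \eqref{orth}.

For \eqref{inc}, take a maximal subset of $\cX_1\cap B$ with at most $\lceil r^\alpha\rceil$ points in each dyadic square of side $r/M$, for $1\le r\le R$. Every omitted point lies in a square where this bound is attained. The maximal such squares are disjoint, and each contains $\lesssim r^\alpha$ points of $\cX$. So the subset has $\gtrsim R^\alpha$ points. Discard a fixed proportion to make it $1/M$-separated, and rescale $B$ to the unit square. The resulting set $P$ and the sets $\Theta(\xi)$ satisfy the hypotheses of Theorem~\ref{WW}, with $\eps_1=2\eps$ and $\eps_2=c\eps/2$. By \eqref{frost} we may take $G\ll R^{\max(0,\,\delta-\alpha^*)}$.

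Suppose that $z$ makes $\gamma$ active at $\xi\in B$. The second coordinate of $\xi\gamma$ is $d(\gamma)(\sigma_\gamma\xi_1+\xi_2)$, and it varies by $o(1)$ on $B$. So $(\gamma,z)$ confines $\sigma_\gamma\xi_1+\xi_2$ to an interval of length $O(R^\eps/M)$. After rescaling, each pair $(\gamma,z)$ accounts for $O(R^\eps)$ of the squares in Theorem~\ref{WW}. That theorem now gives \eqref{inc}.

\medskip\noindent\emph{Step 6: the tubes come from many cells.}
Put $\Lambda=\#\cZ/\#\cX$. Each pair $(\gamma,z)$ is counted for $\lesssim1$ boxes. So there are $\gtrsim T\,\#\mathcal B$ distinct counted pairs. There are $O(R^\delta\#\cZ)$ pairs in all, and hence
\begin{equation}\label{triv}
\Lambda\gtrsim TR^{-\alpha-\delta}.
\end{equation}

For a second bound, let $A$ be the $2R^{1+2\eps}/M$-neighborhood of the boxes in $\mathcal B$. Let $A'$ be the union of the squares of side $1/U$ centered at the points of $\cZ$. For a counted pair $(\gamma,z)$, the square at $z$ lies in $A\gamma$. Also $|A|\lesssim\#\mathcal B\,(R/M)^2$ and $|A'|=U^{-2}\#\cZ$. Lemma~\ref{mix}, multiplied by $U^2$, gives
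\[
T\,\#\mathcal B\lesssim R^\delta\,\#\mathcal B\,(R/M)^2\,\#\cZ+R^{\delta/2}\,(R\,\#\mathcal B\,\#\cZ)^{1/2}.
\]
If the first term is the larger, then $\#\cZ\gtrsim M^2R^{-3}$. By \eqref{sparse} and $t\le\omega/10$, this gives $\Lambda\gtrsim1$. Otherwise $\#\cZ\gtrsim T^2R^{-1-\delta}\#\mathcal B$. In both cases
\begin{equation}\label{exp}
\Lambda\gtrsim\min\bigl(1,\ T^2R^{-1-\alpha-\delta}\bigr).
\end{equation}

\medskip\noindent\emph{Step 7: conclusion.}
We show that $\Lambda\gtrsim\kappa^p$. Since $\kappa\lesssim1$, we may replace $\kappa$ by $\min(\kappa,1)$.

If $\kappa\le R^{-\delta/2}$, then \eqref{orth} and \eqref{triv} give $\Lambda\gtrsim\kappa^2R^{\delta-1}\ge\kappa^p$. If $\alpha\le\delta$, then \eqref{inc} and \eqref{triv} give $\Lambda\gtrsim\kappa^{3/2}\ge\kappa^p$.

There remains the case $\kappa>R^{-\delta/2}$ and $\alpha>\delta$. For $\alpha\le2-\delta$, the square of \eqref{inc} is $T^2\gtrsim\kappa^3R^{3\delta+\alpha}$. For $\alpha>2-\delta$, \eqref{inc} reads $T\gtrsim\kappa^{3/2}R^{1+\delta}$, and its product with \eqref{orth} is $T^2\gtrsim\kappa^{7/2}R^{3\delta+\alpha}$. So \eqref{exp} gives
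\[
\Lambda\gtrsim\min\bigl(1,\ \kappa^{7/2}R^{2\delta-1}\bigr).
\]
The inequality $\kappa^{7/2}R^{2\delta-1}\ge\kappa^p$ is linear in $\log\kappa$. It holds at $\kappa=1$ because $\delta\ge1/2$. At $\kappa=R^{-\delta/2}$ it reads $R^{\delta/4-1}\ge R^{-1}$. So it holds throughout the range.

By \eqref{level} and Lemma~\ref{maj},
\[
M^\omega\lessapprox H_0^p\kappa^p\,\#\cX\lesssim H_0^p\,\#\cZ\ll\E(2U)\lessapprox M^\omega R^{-\omega/2}.
\]
The total loss is $R^{C\eps}$ with $C$ absolute. For $\eps<\omega/(4C)$ this is a contradiction.
\end{proof}

\section{From the torus to the circle}\label{sec:circle}

Put
\[
S_N(\theta)=g_N((0,\theta))=N^{-2\delta}\sum_n\psi(n/N)\cR(n)e(n\theta).
\]
Since $(0,\theta)\gamma=\theta v_\gamma$, \eqref{split} and Theorem~\ref{main} give, whenever $N=YU$ with $U\ge2$,
\begin{equation}\label{push}
|S_N(\theta)|\ll Y^{-2\delta}\sum_{\gamma\in\Omega(Y)}H\bigl(z(\theta v_\gamma)\bigr),\qquad\sum_zH(z)^p\ll U^\eps .
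\end{equation}

\begin{proposition}\label{large}
$\int_\T|S_N|^{2/\beta}\ll N^{-1+\eps}$.
\end{proposition}

\begin{proof}
Let $W\subset\T$ be a nonempty $1/N$-separated set on which $|S_N|\ge\lambda$. Use \eqref{push} with $Y\asymp(\#W)^{1/(2+2\delta)}$, so that $Y\ll N^{1/3}$. Let $\nu(z)$ be the number of pairs $(\theta,\gamma)\in W\times\Omega(Y)$ with $z(\theta v_\gamma)=z$. Then $\sum_z\nu(z)^2$ is at most the number of solutions of
\[
\|\theta v_\gamma-\theta'v_{\gamma'}\|\ll Y/N,\qquad\theta,\theta'\in W,\quad\gamma,\gamma'\in\Omega(Y).
\]

If $\gamma\ne\gamma'$, then $v_\gamma$ and $v_{\gamma'}$ are linearly independent. So $(\theta,\theta')\mapsto\theta v_\gamma-\theta'v_{\gamma'}$ preserves Haar measure on $\T^2$. The squares of side $1/N$ around the solutions are disjoint and map into a disc of radius $O(Y/N)$. Hence there are $O(Y^2)$ solutions $(\theta,\theta')$.

If $\gamma=\gamma'$, multiplying by $\gamma^{-1}$ gives $\|\theta-\theta'\|\ll Y^2/N$. Also $\|(\theta-\theta')d(\gamma)\|\ll Y/N$. These conditions confine $\theta-\theta'$ to $O(1+Y^3/N)=O(1)$ intervals of length $O(1/N)$. Hence there are $O(\#W)$ solutions.

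Altogether $\sum_z\nu(z)^2\ll Y^{4\delta+2}+Y^{2\delta}\#W\ll Y^{2\delta}\#W$. The conjugate exponent $p'$ is less than $2$ and $\nu$ is integer valued, so $\nu^{p'}\le\nu^2$. Sum \eqref{push} over $W$ and apply H\"older's inequality:
\[
\lambda\,\#W\ll N^\eps Y^{-2\delta}(Y^{2\delta}\#W)^{1/p'}.
\]
That is, $\lambda\ll N^\eps(Y^{2\delta}\#W)^{-\delta/2}\asymp N^\eps(\#W)^{-\beta/2}$. So the set where $|S_N|\ge\lambda$ has measure $O(N^{-1+\eps}\lambda^{-2/\beta})$. Sum over dyadic $\lambda\ge1/N$; the smaller values contribute at most $1/N$.
\end{proof}

Let $\fM(D)$ be the set of $\theta\in\T$ within $D/N$ of a fraction with denominator at most $D$.

\begin{proposition}\label{minor}
If $2/\beta<s<p$, there is $c>0$ such that
\[
N\int_{\T\setminus\fM(D)}|S_N|^s\ll D^{-c}\qquad(1\le D\le N^{1/10}).
\]
\end{proposition}

\begin{proof}
\emph{Outside $\fM(N^{1/10})$.} Let $\theta\notin\fM(N^{1/10})$, and take $Y$ of the size of a small constant times $N^{1/10}$. The points $z(\theta v_\gamma)$, $\gamma\in\Omega(Y)$, are distinct. Otherwise a nonzero coordinate $r\ll Y$ of some $v_\gamma-v_{\gamma'}$ would satisfy $\|r\theta\|\ll Y/N$. So \eqref{push} and H\"older's inequality give $|S_N(\theta)|\ll N^\eps Y^{-2\delta/p}=N^\eps Y^{-\delta^2}$. With Proposition~\ref{large}, this range contributes $O(N^{-c})$.

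\emph{Inside $\fM(N^{1/10})$.} Let $Q,K\le2N^{1/10}$ be powers of two. Let $\fM_{Q,K}$ consist of the $\theta=a/r+\vartheta$ with $(a,r)=1$, $Q/2<r\le Q$, and $K/2<N|\vartheta|\le K$; for $K=1$ omit the lower bound on $\vartheta$. It suffices to prove that
\begin{equation}\label{QK}
N\int_{\fM_{Q,K}}|S_N|^s\ll(QK)^{-c}.
\end{equation}
Take $U=CQ^2K$, with $C$ a large power of two, and $Y=N/U$. Put $u=p/(p-s)$. The condition $s>2/\beta$ is equivalent to $\delta u>1+2\delta$. By \eqref{push} and H\"older's inequality, the left side of \eqref{QK} is
\[
\ll\sum_z\nu(z)H(z)^s\ll U^\eps\Bigl(\sum_z\nu(z)^u\Bigr)^{1/u},
\]
where now
\[
\nu(z)=Y^{-2\delta}\sum_{\gamma\in\Omega(Y)}N\,\bigl|\{\theta\in\fM_{Q,K}:z(\theta v_\gamma)=z\}\bigr|.
\]

We have $\theta v_\gamma=av_\gamma/r+\vartheta v_\gamma$ with $|\vartheta v_\gamma|\ll K/U=1/(CQ^2)$. Distinct rational points of order at most $Q$ are at least $Q^{-2}$ apart. So $z$ determines the point $av_\gamma/r\in\T^2$, whose order is exactly $r$, and it determines $\vartheta v_\gamma$ up to $O(1/U)$. In particular $z$ determines $r$ and the cyclic subgroup $L\subset(\Z/r\Z)^2$ generated by $v_\gamma$. It also confines $\sigma^*_\gamma$ to $O(1)$ of the $K$ intervals $I=[j/K,(j+1)/K]$. Given $z$ and $\gamma$, the residue $a$ is determined and $\vartheta$ lies in an interval of length $O(1/N)$.

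Each triple $(r,L,I)$ arises from $O(QK)$ points $z$. Indeed there are at most $r$ choices of $av_\gamma/r$, and $\vartheta v_\gamma$ lies within $O(1/U)$ of a fixed segment of length $O(K/U)$. Let $n(r,L,I)$ count the $\gamma\in\Omega(Y)$ such that $v_\gamma$ generates $L$ and $\sigma^*_\gamma\in I$. Then
\[
\sum_z\nu(z)^u\ll QK\sum_{r,L,I}\bigl(Y^{-2\delta}n(r,L,I)\bigr)^u .
\]

Write $\gamma=\gamma_1\gamma_2$ with $\gamma_1\in\Omega(Q)$. Then $d(\gamma_2)\asymp Y/Q$ and $\sigma^*_{\gamma_2}=\sigma^*_\gamma+O(Q^2/Y^2)$. By \eqref{frost}, for a given $I$ there are $O((Y/Q)^{2\delta}K^{-\delta})$ possible $\gamma_2$. Each of them permutes the subgroups $L$. Let $n(r,L)$ count the $\gamma_1\in\Omega(Q)$ such that $v_{\gamma_1}$ generates $L$. Minkowski's inequality in $(r,L)$ gives
\[
\sum_z\nu(z)^u\ll QK^{2-\delta u}\sum_{r,L}\bigl(Q^{-2\delta}n(r,L)\bigr)^u .
\]

Two primitive rows generate the same $L$ only if $r$ divides their determinant. By the divisor bound,
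\[
\sum_{r,L}n(r,L)^2\ll Q^{1+2\delta}+Q^{4\delta+\eps}\ll Q^{4\delta+\eps}.
\]
Also $n(r,L)\ll Q^\delta$. For large $Q$, write $\gamma_1=\gamma_3\gamma_4$ with $\gamma_3\in\Omega(c_1\sqrt Q)$ and $c_1$ small. There are $O(Q^\delta)$ possible $\gamma_4$. For each of them at most one $\gamma_3$ is possible, since the rows of two different ones have a nonzero determinant of absolute value less than $r$. Therefore
\[
\sum_z\nu(z)^u\ll Q^{1+2\delta-\delta u+\eps}K^{2-\delta u}.
\]
Both exponents are negative for small $\eps$, because $\delta u>1+2\delta\ge2$. This proves \eqref{QK}.
\end{proof}

\section{Denominators}\label{sec:den}

\paragraph{The singular series} Put
\[
\fS_q(n)=q\,\#\{g\in G_q:d(g)\equiv n\ (\mathrm{mod}\ q)\}/\#G_q .
\]
The group generated by $\Gamma$ is not elementary, so it is Zariski dense in $\SL_2$. By strong approximation \cite{MVW,Weis}, its closure in $\SL_2(\widehat\Z)$ contains the kernel of reduction modulo some $q_0$. For $q_0\mid q$, the second row of a uniform element of $G_q$ is therefore uniform among the primitive rows in its class modulo $q_0$. This gives
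\begin{equation}\label{sing}
\fS_q(n)=\fS_{q_0}(n)\prod_{\ell\mid q,\ \ell\nmid q_0}\Bigl(1-\frac{c_\ell(n)}{\ell^2-1}\Bigr).
\end{equation}
Here $\ell$ is prime, and the Ramanujan sum $c_\ell(n)$ is $\ell-1$ if $\ell\mid n$ and $-1$ otherwise.

Define $\fS(n)$ by extending the product to all $\ell\nmid q_0$. The functions $\fS_q$ and $\fS$ are uniformly bounded. We have $\fS(n)\gg\varphi(n)/n$ for admissible $n$, and $\fS(n)=0$ otherwise. For $q=q_0D!$, the mean of $|\fS-\fS_q|^2$ over $n\le X$ is $O(1/D)$.

Suppose that $\cG$ contains the four words $PxyP'$, with $x,y\in\{1,2\}$, for some fixed and possibly empty words $P,P'$. Then one can take $q_0=1$, and every integer is admissible. Indeed the quotients $\gamma\gamma'^{-1}$ of these words include the conjugates by $P$ of $\sm1011$ and $\sm01{-1}2$, which generate $\SL_2(\Z)$.

\paragraph{The major arcs} Fix $D$, put $q=q_0D!$, and let $N\to\infty$. Set
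\[
f(n)=N^{1-2\delta}\psi(n/N)\cR(n),\qquad f^*(n)=2\delta c_\Gamma\,\psi(n/N)(n/N)^{2\delta-1}\fS_q(n).
\]
Then $NS_N(\theta)=\sum f(n)e(n\theta)$. Define $S^*_N$ from $f^*$ in the same way. Lemma~\ref{equi} and partial summation give
\begin{equation}\label{major}
\sup_{\fM(D)}|S_N-S^*_N|=o(1),\qquad\sum_n\bigl(f(n)-f^*(n)\bigr)f^*(n)=o(N).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{A}]
Here $\beta>1$, so Proposition~\ref{minor} applies with $s=2$. The set $\fM(D)$ has measure $O_D(1/N)$. By \eqref{major} and Parseval's identity,
\begin{align*}
\frac1N\sum_n|f(n)-f^*(n)|^2&=N\int_\T|S_N|^2-N\int_\T|S^*_N|^2+o(1)\\
&\le N\int_{\T\setminus\fM(D)}|S_N|^2+o(1)\ll D^{-c}+o(1).
\end{align*}
Replacing $\fS_q$ by $\fS$ costs $O(1/D)$. Let $D\to\infty$, and then sum over powers of two $N$, using $\sum_N\psi(n/N)^2\ge1/2$. This proves the mean square formula. The second assertion follows because the integers with $\varphi(n)/n<\eta$ have upper density $O(\eta)$.
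\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Here $\beta\le1$. Proposition~\ref{large} and H\"older's inequality give $\int|S_N|^2\ll N^{-\beta+\eps}$, that is, $\sum f(n)^2\ll N^{2-\beta+\eps}$. Since $\sum f(n)\gg N$, the Cauchy--Schwarz inequality shows that $f$ is supported on $\gg N^{\beta-\eps}$ integers. The two dimensions quoted in the introduction give $\beta>0.9976$ and $\beta>0.7156$.

For the alphabet $\{1,2\}$ we have $q_0=1$ and $2/\beta<3<p$. Given a large $n$, choose $N$ with $2N\le n<4N$. By \eqref{sing}, the Fourier coefficient of $\fS_q$ at a fraction of denominator $r$ is $O(r^{-2})$. So $|S^*_N|\ll1/D+o(1)$ outside $\fM(D)$, while $N\int|S^*_N|^2\ll1$. Together with \eqref{major} and Proposition~\ref{minor} for $s=3$, this yields
\[
\bigl|(f*f*f)(n)-(f^**f^**f^*)(n)\bigr|\ll N^2\bigl(D^{-c}+D^{-1}+o(1)\bigr).
\]
By \eqref{sing}, for large $N$,
\[
(f^**f^**f^*)(n)\gg N^2\prod_{\ell\le D}\Bigl(1-\frac{c_\ell(n)}{(\ell^2-1)^3}\Bigr)\gg N^2,
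\]
with constants independent of $D$. For a large fixed $D$ it follows that $(f*f*f)(n)>0$.
\end{proof}

\section{Good lattice points}\label{sec:lat}

By \eqref{mult}, if $\sum_{\gamma\in\cG}(2d(\gamma))^{-2t}>1$, then $\sum_{\gamma\in\Gamma}d(\gamma)^{-2t}$ diverges, and so $\delta\ge t$.

\begin{proof}[Proof of Corollary~\ref{D}(i)]
Let $t=0.7072>1/\sqrt2$, and consider the transfer operator
\[
\mathcal Lh(x)=\sum_{a=1}^3(a+x)^{-2t}h\Bigl(\frac1{a+x}\Bigr).
\]
Let $\lambda$ be its leading eigenvalue. As a function of $t$, $\log\lambda$ is convex. It equals $\log3$ at $0$ and vanishes at the dimension of $\{1,2,3\}$, which exceeds $0.7056$. Hence $\log\lambda\ge-0.0016\log3/0.7056$, and $\lambda>0.9975$. The eigenfunction $h=\lim\lambda^{-k}\mathcal L^k1$ is a limit of positive combinations of functions $(d'x+d)^{-2t}$ with $0\le d'\le d$. So $h$ is nonincreasing and $(1+x)^{2t}h(x)$ is nondecreasing.

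Add the piece $343$, with matrix $\sm4{13}{13}{42}$, to the pieces $1,2,3$. All four map $[1/4,4/5]$ into itself, and the new one maps it below $0.31$. On this interval the new piece contributes
\[
(13x+42)^{-2t}h\Bigl(\frac{4x+13}{13x+42}\Bigr)\ge\Bigl(52.4\cdot\frac{1.31}{1.25}\Bigr)^{-2t}h(x)>0.0034\,h(x).
\]
The enlarged operator thus multiplies $h$ by more than $1.0009$. So the sum of $d(w)^{-2t}$ over the concatenations $w$ of $k$ pieces grows exponentially in $k$. These words are distinct, and their lengths lie in $[k,3k]$.

It follows that, for a suitable large even length, the set $\cG$ of all words $2w2$ of that length has $\delta\ge t$. It contains four words $PxyP'$. By Theorem~\ref{A}, almost every $n$ is the denominator of some $a/n=[0;a_1,\dots,a_k]$ in $\Gamma$.

The minimum defining $\rho$ is attained at a convergent \cite{BN}, so
\[
n/\rho(a,n)=\max_i\bigl(a_i+[0;a_{i+1},\dots,a_k]+[0;a_{i-1},\dots,a_1]\bigr).
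\]
In our words every tail is at most $4/5$, and the two tails next to a $4$ are at most $4/13$. The maximum is therefore at most $\max(3+8/5,\ 4+8/13)=60/13$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}(ii)]
We quote three facts from \cite{CK}; the last two are in the proof of its Theorem~C.
\begin{itemize}
\item For a word of ones, $\Phi/d^2=C_{\mathrm g}\log d+O(1)$, where $C_{\mathrm g}<0.5441$.
\item Up to $O(1)$, $\Phi/d^2$ is the sum over the digits of a smooth function of the digit and its two tails.
\item Only $O(X^{1.576})$ words over $\{1,2,3,4\}$ have $d\le X$ and $\Phi\ge0.584\,d^2\log d$.
\end{itemize}
Tails depend exponentially weakly on distant digits. So for bounded digits, $\Phi/d^2$ and $\log d$ are additive under concatenation up to $O(1)$ per junction.

The alphabet $\{1,2,3,4\}$ has dimension greater than $0.7889$ \cite{PV}. Hence there are $\gg X^{1.5778}/\log X$ words of one length with $X/2<d\le X$ and $\Phi<0.584\,d^2\log d$. Append to each the same string of ones, with denominator $\asymp X^{0.115}$, so that the length is even. Let $\cG$ consist of these words and the four words $xy1\dots1$ of the same length.

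For large $X$ we have $\delta\ge0.7075>1/\sqrt2$, because $2\cdot1.115\cdot0.7075<1.5778$. Every long word of $\Gamma$ satisfies
\[
\frac{\Phi}{d^2\log d}\le\frac{0.584+0.115\cdot0.5441}{1.115}+O\Bigl(\frac1{\log X}\Bigr)<0.58 .
\]
Theorem~\ref{A} completes the proof.
\end{proof}

\section{Open problems}\label{sec:open}

\begin{enumerate}
\item \emph{Three digits.} Does Theorem~\ref{A} hold for $\{1,2,3\}$? Proposition~\ref{large} leaves open that $|S_N|$ is as large as $N^{-0.4988}$ on most of the circle, and a bound below $N^{-1/2}$ is needed. In that case the points $\theta v_\gamma$ already fill the torus, so further progress seems to require cancellation between different prefixes.
\item \emph{The threshold $1/2$.} Does Theorem~\ref{A} hold for all $\delta>1/2$? This is the natural route to the typical size of $m(n)$ asked for in \cite{CK}.
\item \emph{Smaller dimensions.} Is Theorem~\ref{C} true for $\delta<1/2$?
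\end{enumerate}

\appendix
\section{Proof of Lemma~\ref{equi}}

Write $\gamma x=(b'x+b)/(d'x+d)$ and $j(\gamma,x)=d'x+d$. For an irreducible unitary representation $\tau$ of $G_q$ put
\[
\mathcal L_{s,\tau}F(x)=\sum_{\gamma\in\cG}j(\gamma,x)^{-2s}\tau(\gamma)^{-1}F(\gamma x).
\]
This is a holomorphic family of compact operators on the bounded holomorphic vector-valued functions on the disc $|x-1|<3/2$. For $\Re s>\delta$, the series $\sum_{\gamma\in\Gamma}d(\gamma)^{-2s}\tau(\gamma)^{-1}$ is obtained by applying $(1-\mathcal L_{s,\tau})^{-1}$ to constant functions and evaluating at $x=0$.

We use the Ruelle--Perron--Frobenius theorem and Bowen's formula \cite{PP,PV}. For trivial $\tau$ and $s=\delta$, the operator has the simple leading eigenvalue $1$, with an eigenfunction $h$ that is positive on $[0,1]$. The corresponding series has a simple pole at $\delta$ with positive residue. By character orthogonality and the Wiener--Ikehara theorem, it remains to show that $1$ is an eigenvalue of $\mathcal L_{\delta+it,\tau}$ only if $t=0$ and $\tau$ is trivial.

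Let $F\ne0$ be fixed by $\mathcal L_{\delta+it,\tau}$, and put $F_1=F/h$ on the limit set. It does not vanish identically there, since $F$ is holomorphic. If $|F_1|$ is maximal at $x_0$, then by convexity it is maximal at every $\gamma x_0$. These points are dense, so $|F_1|$ is constant. Equality in the triangle inequality gives
\[
F_1(x)=j(\gamma,x)^{-2it}\tau(\gamma)^{-1}F_1(\gamma x)\qquad(\gamma\in\Gamma).
\]
Take a nonempty word $\gamma\equiv1\pmod q$, and let $x$ be its attracting fixed point. Then $j(\gamma,x)$ is the larger eigenvalue $\lambda_\gamma$ of $\gamma$, and $\lambda_\gamma^{2it}=1$.

Suppose that $t\ne0$. Then all these numbers $\log\lambda_\gamma$ lie in a discrete subgroup of $\mathbb R$. Let $\gamma,\gamma'\equiv1\pmod q$ be powers of two different words of $\cG$. They have no common eigenvector. Let $a,a'$ be the diagonal entries of $\gamma'$ in an eigenbasis of $\gamma$. Then $aa'\ne1$, and
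\[
\operatorname{tr}(\gamma^k\gamma')=a\lambda_\gamma^k+a'\lambda_\gamma^{-k}.
\]
So $\lambda_{\gamma^k\gamma'}/\lambda_\gamma^k\to a>0$. By discreteness the ratio equals $a$ for large $k$. The trace is then $a\lambda_\gamma^k+a^{-1}\lambda_\gamma^{-k}$, which contradicts $aa'\ne1$.

Hence $t=0$, and $F_1(\gamma x)=F_1(x)$ whenever $\gamma\equiv1\pmod q$. These points $\gamma x$ are dense in the limit set, so $F_1$ is constant. Its value is a nonzero vector fixed by $\tau$, and therefore $\tau$ is trivial. \qed

\begin{thebibliography}{99}\small
\bibitem{BN} I. Borosh, H. Niederreiter, Optimal multipliers for pseudo-random number generation by the linear congruential method, BIT 23 (1983) 65--74.
\bibitem{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss, S. Mozes, Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus, J. Amer. Math. Soc. 24 (2011) 231--280.
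\bibitem{BG} J. Bourgain, L. Guth, Bounds on oscillatory integral operators based on multilinear estimates, Geom. Funct. Anal. 21 (2011) 1239--1295.
\bibitem{BK} J. Bourgain, A. Kontorovich, On Zaremba's conjecture, Ann. of Math. 180 (2014) 137--196.
\bibitem{CK} P. Chaudhary, K. Khandelwal, The golden ratio and the spacings of multiples modulo $p$, arXiv preprint, November 2026.
\bibitem{FK} D. A. Frolenkov, I. D. Kan, A strengthening of a theorem of Bourgain--Kontorovich II, Moscow J. Combin. Number Theory 4 (2014) 78--117.
\bibitem{Haag} U. Haagerup, An example of a non nuclear $C^*$-algebra, which has the metric approximation property, Invent. Math. 50 (1979) 279--293.
\bibitem{Hensley} D. Hensley, A polynomial time algorithm for the Hausdorff dimension of continued fraction Cantor sets, J. Number Theory 58 (1996) 9--45.
\bibitem{Huang} S. Huang, An improvement to Zaremba's conjecture, Geom. Funct. Anal. 25 (2015) 860--914.
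\bibitem{Kan} I. D. Kan, A strengthening of the Bourgain--Kontorovich method: three new theorems, Sb. Math. 212 (2021) 921--964.
\bibitem{Lalley} S. P. Lalley, Renewal theorems in symbolic dynamics, with applications to geodesic flows, noneuclidean tessellations and their fractal limits, Acta Math. 163 (1989) 1--55.
\bibitem{MOW} M. Magee, H. Oh, D. Winter, Uniform congruence counting for Schottky semigroups in $\SL_2(\Z)$, J. Reine Angew. Math. 753 (2019) 89--135.
\bibitem{MVW} C. R. Matthews, L. N. Vaserstein, B. Weisfeiler, Congruence properties of Zariski-dense subgroups I, Proc. London Math. Soc. 48 (1984) 514--532.
\bibitem{Nied} H. Niederreiter, Quasi-Monte Carlo methods and pseudo-random numbers, Bull. Amer. Math. Soc. 84 (1978) 957--1041.
\bibitem{OS} T. Orponen, P. Shmerkin, Projections, Furstenberg sets, and the $ABC$ sum-product problem, arXiv:2301.10199.
\bibitem{PP} W. Parry, M. Pollicott, Zeta functions and the periodic orbit structure of hyperbolic dynamics, Ast\'erisque 187--188 (1990).
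\bibitem{PV} M. Pollicott, P. Vytnova, Hausdorff dimension estimates applied to Lagrange and Markov spectra, Zaremba theory, and limit sets of Fuchsian groups, Trans. Amer. Math. Soc. Ser. B 9 (2022) 1102--1159.
\bibitem{RW} K. Ren, H. Wang, Furstenberg sets estimate in the plane, arXiv:2308.08819.
\bibitem{Shk} I. D. Shkredov, On some results of Korobov and Larcher and Zaremba's conjecture, arXiv:2603.14116.
\bibitem{WW1} H. Wang, S. Wu, Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities, arXiv:2411.08871.
\bibitem{WW2} H. Wang, S. Wu, Two-ends Furstenberg estimates in the plane, arXiv:2509.21869.
\bibitem{Weis} B. Weisfeiler, Strong approximation for Zariski-dense subgroups of semi-simple algebraic groups, Ann. of Math. 120 (1984) 271--315.
\bibitem{Zaremba} S. K. Zaremba, La m\'ethode des ``bons treillis'' pour le calcul des int\'egrales multiples, in: Applications of Number Theory to Numerical Analysis, Academic Press, 1972, 39--119.
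\bibitem{Zhang} X. Zhang, Expansion in $\SL_2(\Z/q\Z)$ and Zaremba's conjecture, arXiv:2605.02518.
\end{thebibliography}

\end{document}
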